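# Global stability of Couette flow in two-dimensional ideal MHD under isomagnetic perturbations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study ideal incompressible MHD on $\mathbb T\times\mathbb R$ near Couette flow with a uniform parallel magnetic field. Knobel proved stability up to time $\varepsilon^{-1}$ for perturbations of size $\varepsilon$ with Gevrey exponent above $1/2$. We prove stability up to time $c_0/\mu$, where $\mu$ measures the variation of the Alfvén period among the initial field lines. The lifespan is at least of order $\varepsilon^{-2}$ for perturbations with zero horizontal average. It is infinite when the initial field is an area-preserving deformation of the uniform field; these global solutions scatter to two Alfvén waves. Every positive Gevrey exponent is allowed.

## 1. Introduction

On $\mathbb T\times\mathbb R$, with $\mathbb T=\mathbb R/2\pi\mathbb Z$, consider
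$$
\partial_tV+V\cdot\nabla V+\nabla p=B\cdot\nabla B,\qquad \partial_tB+V\cdot\nabla B=B\cdot\nabla V,\qquad \operatorname{div}V=\operatorname{div}B=0 .
$$
Write $V=(y,0)+v$ and $B=(\alpha,0)+b$, with $\alpha\ne0$. We denote by $\bar f$ the average in the periodic variable, and put $f_{\ne}=f-\bar f$. The $L^2$ norm is $\|\cdot\|$, frequencies are $\xi=(k,\eta)$, and
$$\|f\|_{G^{s,r}}=\|e^{r\langle\xi\rangle^s}\hat f\|.$$

### Previous results

The best nonlinear result I know is Knobel's [K, Theorem 1]. For mean-free data of size $\varepsilon$ with Gevrey exponent $s_0>1/2$, the solution exists and remains $O(\varepsilon)$ in Couette coordinates for $t\le c_0\varepsilon^{-1}$. Vorticity and current grow linearly on this interval if the $H^{-1}$ norm of the data is comparable to $\varepsilon$. Remark 2 of [K] expects this time scale to be optimal.

For the *linearized* ideal equations, Liang, Wu and Zhai [LWZ] and Li [Li] proved sharp growth and decay rates, and [Li] proved scattering. The known global nonlinear results near this equilibrium use dissipation; see [ZZ, WYZ]. Global ideal results without shear, starting with [BSS], use the spatial separation of Alfvén waves, which does not occur on closed field lines.

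### The new result

Fix $s_0\in(0,1]$ and put
$$s=\min(s_0/2,\,1/20),\qquad \sigma=2s/3 .$$
For small $b_{\rm in}$, the field lines of $B_{\rm in}$ are closed graphs $y=c+h(x,c)$. We label them by their mean height $c$, so that $\bar h=0$. Define
$$
A(c)=2\pi\Big(\int_0^{2\pi}\frac{dx}{B_{{\rm in},1}(x,c+h(x,c))}\Big)^{-1},\qquad \mu=\|A-\alpha\|_{G^{s,1}} .
$$
Thus $2\pi/|A(c)|$ is the period of the flow of $B_{\rm in}$ on the line $c$.

**Theorem 1.** Let $\alpha\neq0$, $0<s_0\le1$ and $r_0>0$. There are $\varepsilon_0,c_0,r_1,C>0$ with the following property. Let the data be divergence-free, with $\varepsilon=\|(v_{\rm in},b_{\rm in})\|_{G^{s_0,r_0}}\le\varepsilon_0$. Then
$$
\mu\le C\big(\|\bar b_{\rm in}\|_{G^{s_0,r_0}}+\|b_{\rm in}\|_{G^{s_0,r_0}}^2\big),\tag{1.1}
$$
and the smooth solution exists for $0\le t\le c_0/\mu$, and for all $t\ge0$ if $\mu=0$. On this interval the following hold.

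**(a) Stability.** There is a phase $\Phi(t,y)$ with $\|\Phi_t-y\|_{G^{\sigma,r_1}}\le C\varepsilon$ such that
$$
\|(v_1,b_1)(t,x+\Phi,y)\|_{G^{\sigma,r_1}}+\langle t\rangle\|(v_2,b_2)(t,x+\Phi,y)\|_{G^{\sigma,r_1}}\le C\varepsilon .
$$

**(b) Growth.** With $m_0=c_0\|(v_{\rm in},b_{\rm in})_{\ne}\|-C\varepsilon^{3/2}$,
$$
\|(v,b)_{\ne}(t)\|\ge m_0,\qquad m_0t-C\varepsilon\le\|(\operatorname{curl}v,\operatorname{curl}b)(t)\|\le C\varepsilon\langle t\rangle .
$$

**(c) Scattering.** If $\mu=0$, there are $U_\infty(y)$ and $f_\pm(x,y)$ such that
$$
\big\|(V_1\pm B_1)(t,x+tU_\infty,y)-U_\infty\mp\alpha-f_\pm(x\pm\alpha t,y)\big\|_{G^{\sigma,r_1}}\le C\varepsilon\langle t\rangle^{-1}.
$$

This improves [K] in three ways.

1. **Global existence.** We have $\mu=0$ whenever $B_{\rm in}$ is the push-forward of $(\alpha,0)$ by an area-preserving diffeomorphism close to the identity (an *isomagnetic* perturbation). The small velocity perturbation is arbitrary. In particular, $b_{\rm in}=0$ is allowed.
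2. **Longer lifespan.** If $\bar b_{\rm in}=0$, the lifespan is $\gtrsim\varepsilon^{-2}$. With no condition on the mean it is $\gtrsim\varepsilon^{-1}$.
3. **Lower regularity.** Every $s_0>0$ is allowed. For the Euler equations, by contrast, the exponent $1/2$ is a true threshold [BM, DM].

The norm in (a) has a smaller Gevrey exponent than that of the data, whereas [K] keeps the exponent on its shorter interval. I do not prove global existence when $\mu\ne0$.

### Method

In labels adapted to the magnetic field, as in [LXZ], each field line is a string forced by the pressure. At frequencies much smaller than $t$, this force is integrable in time (Section 3). Higher frequencies nearly solve the linearized displacement equation of [FR]. We show that its solutions grow at most like $\exp(Ct^{1/n})$, for any fixed large $n$ (Section 5). The main tool is an operator version of the Ermakov–Lewis invariant [Le]. Coordinates following the perturbed shear, and weights that decrease at critical times, are ideas from [BM].

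## 2. Lagrangian formulation

Replacing $B$ by $-B$, we assume $\alpha>0$. We use two standard facts.

**(G1)** Gevrey classes are stable under products, composition, inversion, implicit functions and finite-time flows, with a loss of radius (see [KMR]). In particular, if $g$ is small in $G^{s,r}$, then for some $r'=r'(s,r)>0$,
$$\|f\circ(\mathrm{id}+g)\|_{G^{s,r'}}\lesssim\|f\|_{G^{s,r}},\qquad\|(\mathrm{id}+g)^{-1}-\mathrm{id}\|_{G^{s,r'}}\lesssim\|g\|_{G^{s,r}} .$$

**(G2)** The solution continues, and stays in $G^{s_0,r}$ for some $r>0$, as long as its $H^4$ norm is bounded. On any fixed time interval, sufficiently small data give a solution of size $O(\varepsilon)$ in such a space. This is the Gevrey energy method of [LO]. In Couette coordinates, $w=\langle\nabla\rangle^4e^{r(t)\langle\nabla\rangle^{s_0}}(v,b)$ satisfies
$$
\tfrac d{dt}\|w\|^2\le C(t)(1+\|(v,b)\|_{H^4})\|w\|^2+\big(2\dot r+C(t)r\|w\|\big)\|\langle\nabla\rangle^{s_0/2}w\|^2,
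$$
and one chooses $r(t)$ to cancel the last term.

**Labels.** Write $B_{\rm in}=(\Psi_y,-\Psi_x)$. Its field lines $y=y_0+h_0(x,y_0)$ solve
$$
h_0\Big(\alpha+\int_0^1\bar b_{{\rm in},1}(y_0+\theta h_0)\,d\theta\Big)=-\Psi_{\ne}(x,y_0+h_0).
$$
By (G1), $h_0$ and $h$ are bounded in some $G^{s_0,r}$ by $C\|b_{\rm in}\|_{G^{s_0,r_0}}$. Put $a=x+\partial_x^{-1}h_c$. Then $da\,dc=dx\,dy$ and
$$B_{\rm in}\cdot\nabla a=(1+h_c)B_{{\rm in},1}=\partial_c[\Psi(x,c+h)].$$
The right side depends only on $c$, so it equals $A(c)$. Hence $B_{\rm in}\cdot\nabla=A\partial_a$. Averaging in $x$ gives
$$A=\alpha+\overline{(1+h_c)\,b_{{\rm in},1}(x,c+h)},$$
which proves (1.1).

Let $X(t,a,c)$ be the position of the particle with initial labels $(a,c)$. We identify functions of $(x,y)$ with functions of $(a,c)$ through $X$, and write $\{f,g\}=f_ag_c-f_cg_a$. The magnetic field is frozen into the flow, so in labels
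$$
D:=\partial_t+V\cdot\nabla=\partial_t,\qquad \mathcal B:=B\cdot\nabla=A\partial_a,\qquad \partial_xg=\{g,X_2\},\qquad\partial_yg=\{X_1,g\}.
$$
With $\Box=D^2-\mathcal B^2$, the equations become
$$
F:=\Box X=-\nabla p,\qquad\{X_1,X_2\}=1 .
$$
Write
$$
X=(a+\Phi(t,c)+\phi,\;c+\psi),\quad\bar\phi=0,\qquad Y=X-(a+tc,c),\qquad w_\pm=\phi_t\pm A\phi_a .
$$
Then
$$
\{X_1,\psi\}=-\phi_a,\qquad\overline{(1+\phi_a)\psi}=0,\tag{2.1}
$$
$$
\{X_1,F_1\}=\{F_2,X_2\},\qquad\overline{(1+\phi_a)F_1}=-\overline{\psi_aF_2},\tag{2.2}
$$
$$
\Phi_{tt}=\bar F_1,\qquad(\partial_t\mp A\partial_a)w_\pm=(F_1)_{\ne},\qquad F_2=\Box\psi .\tag{2.3}
$$
The first identities in (2.1) and (2.2) are incompressibility and $\operatorname{curl}F=0$. The second ones follow by averaging in $a$ and using decay in $c$.

## 3. The bootstrap and the low frequencies

Let $T_0$ be large. Set
$$Q=2^{100/s},\qquad T_j=Q^jT_0,\qquad L(t)=T_j^{1/100}\quad(T_j<t\le T_{j+1},\ j\ge-1).$$
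By (G1) and (G2), we can choose $\delta=C(T_0)\varepsilon\ge\mu$ so that
$$
\|(Y,Y_t)(t)\|_{G^{s,1}}\le\delta T_0^{-2}\qquad(0\le t\le T_0).\tag{3.1}
$$
Until Section 7, implicit constants are independent of $T_0$, of $\delta$ and of the length of the time interval.

Define the algebra norm
$$|f|_t=\|\langle\xi\rangle^2e^{r(t)\langle\xi\rangle^\sigma}\hat f\|,\qquad r(t)=2-C_*\mu t .$$
Here $C_*$ is fixed below and $c_0\le1/C_*$. Suppose that $T_*\ge T_0$, that $\mu T_*\le c_0$, and that on $[T_0-2,T_*]$
$$
|(w_+,w_-,\Phi_t-c,\Phi_{tc}-1,\psi,\psi_t)|_t\le\delta,\tag{L}
$$
$$
\|P_{>\Lambda}Y(t)\|\le\delta\, e^{-(\Lambda/L(t))^s}\qquad\text{for all }\Lambda\ge L(t)^2,\tag{H}
$$
where $P_{>\Lambda}$ is the projection onto $|\xi|>\Lambda$.

**Proposition 2.** If $T_0$ is large and $\delta,c_0$ are small, then (L) and (H) hold with $\delta/2$ in place of $\delta$.

For $t\le T_0$ this follows from (3.1). The rest of the proof occupies Sections 3–6.

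Let $\partial^\gamma$ denote space-time derivatives. By (L), every Sobolev norm of $(Y,Y_t)$ is $O(\delta t)$. So every Eulerian Sobolev norm of $(v,b)$ is $O(\delta t^C)$. The Eulerian equations give such bounds for $D^j\nabla p$, and therefore
$$\|\partial^\gamma Y\|\lesssim_\gamma\delta t^{C_\gamma}.$$
On a time interval of length at least one, for $\theta>0$ and a suitable $m=m(\gamma,\theta)$, we have the interpolation inequality
$$
\sup\|\partial^\gamma g\|\lesssim(\sup\|g\|)^{1-\theta}\Big(\max_{|\gamma'|\le m}\sup\|\partial^{\gamma'}g\|\Big)^\theta .\tag{3.2}
$$
Apply it on $[t-1,t]$. Since $(\Lambda/L)^s\gtrsim t^{s/100}$, powers of $t$ can be absorbed, and
$$
\|P_{>\Lambda}\partial^\gamma Y(t)\|\lesssim_{\gamma,\theta}\delta\, e^{-(1-\theta)(\Lambda/L(t))^s}\qquad(t\ge T_0-1,\ \Lambda\ge L(t)^2).\tag{3.3}
$$

We write $g=O_\sigma(\varrho)$ if $\|\partial^\gamma g\|_{G^{\sigma,r}}\lesssim_\gamma\varrho$ for some fixed $r>0$ and all $\gamma$.

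**Lemma 3.** The bound (L) holds with $\delta/2$. For $t\ge T_0-1$,
$$
\begin{gathered}
\phi,\ \ \Phi_t-c,\ \ \Phi-t\Phi_t=O_\sigma(\delta),\qquad\psi,\ \ \Phi_c\psi-\phi=O_\sigma(\delta/t),\\
F_2=O_\sigma(\delta/t^2),\qquad F_1=O_\sigma(\delta/t^3).
\end{gathered}
$$

*Proof.* **Step 1: inverting $\partial_y$.** Put $J=t^{1/25}\ge L^4$. For $|\xi|\ge J$ we have $(|\xi|/L)^s\ge|\xi|^{3s/4}$, and $3s/4>\sigma$. Hence (3.3) and $A-\alpha\in G^{s,1}$ give
$$
|\nabla g|_t\lesssim J|g|_t+\delta t^{-100}\tag{3.4}
$$
whenever $g$ is a derivative, of any order $\ge0$, of $\phi$, $\psi$, $\Phi-tc$ or $F$. Now
$$tg_a=-\{X_1,g\}+g_c+\{\phi,g\}-(\Phi_c-t)g_a,$$
and $|\Phi_c-t|_t\lesssim\delta t$. Using $|g_{\ne}|_t\le|g_a|_t$ and absorbing small terms, we get
$$
|g|_t\lesssim t^{-1}|\{X_1,g\}|_t+\big|\overline{(1+\phi_a)g}\big|_t+\delta t^{-90}.\tag{3.5}
$$
Both (3.4) and (3.5) also hold at any fixed radius $r<1$.

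**Step 2: improving (L).** Apply (3.5) to (2.1), to its first two time derivatives, and to (2.2). Since $\partial_t^2X_1=A^2\phi_{aa}+F_1$, we obtain successively
$$
\begin{gathered}
|\psi|_t\lesssim\delta/t,\qquad|\psi_t|_t\lesssim\delta J/t,\\
|\psi_{tt}|_t+|F_2|_t\lesssim J^2t^{-1}(\delta+|F_1|_t),\qquad|F_1|_t\lesssim Jt^{-1}|F_2|_t+\delta t^{-90}.
\end{gathered}
$$
Thus $|F_1|_t+|\nabla F_1|_t\lesssim\delta J^4t^{-2}\le\delta t^{-3/2}$.

The weight $m(\xi)=\langle\xi\rangle^2e^{r(t)\langle\xi\rangle^\sigma}$ satisfies
$$|k|\,|m(\xi)/m(\xi')-1|\lesssim\langle\xi\rangle^{\sigma/2}\langle\xi'\rangle^{\sigma/2}e^{3\langle\xi-\xi'\rangle^\sigma}.$$
In the energy estimate for $w_\pm$, the commutator with $A\partial_a$ therefore contributes at most $C\mu|\langle\nabla\rangle^{\sigma/2}w_\pm|_t^2$. The decrease of $r(t)$ absorbs this if $C_*$ is large. Integrating (2.3) from $T_0$ bounds the left side of (L) by $C\delta T_0^{-1/2}\le\delta/2$.

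**Step 3: higher derivatives.** We show by induction on $j\ge0$ that, at every radius $r<1$,
$$
|\partial_t^i\phi|+t|\partial_t^i\psi|\lesssim\delta\quad(i\le j+1),\qquad|\partial_t^iF_1|\lesssim\delta t^{-2}\quad(i<j).
$$
Since $r<1$ is arbitrary, spatial derivatives of quantities already estimated obey the same bounds. The case $j=0$ follows from (L), (2.1) and (3.5).

For the inductive step, differentiate (2.1) $j+2$ times and (2.2) $j$ times in $t$. Then (3.5) gives
$$
|\partial_t^{j+2}\psi|\lesssim t^{-1}\big(\delta+J|\partial_t^jF_1|\big),\qquad|\partial_t^jF_1|\lesssim\delta t^{-2}+t^{-1}|\langle\nabla\rangle\partial_t^{j+2}\psi| .
$$
Together with (3.4), these bound $\partial_t^{j+2}\psi$ by $C\delta/t$ at every radius $r<1$. The second inequality then bounds $\partial_t^jF_1$, and (2.3) bounds $\partial_t^{j+2}\phi$.

By (2.1), $\partial_a(\Phi_c\psi-\phi)=O_\sigma(\delta/t)$, and
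$$\Phi_c\bar\psi=-\overline{\phi_a\,\Phi_c\psi_{\ne}}=-\overline{\phi_a\phi}+O_\sigma(\delta/t)=O_\sigma(\delta/t).$$
So $\psi=\phi/\Phi_c+O_\sigma(\delta/t^2)$. Applying $\Box$ gives the bound for $F_2$. Then (2.2) gives the bound for $F_1$, first for its nonzero modes and then for its mean. Finally, $\partial_t(\Phi-t\Phi_t)=-t\bar F_1$. ∎

## 4. Sheared coordinates

Fix $T=T_j\le T_*$ with $j\ge0$. Put $I=[T-1,\min(QT,T_*)]$ and $L=T^{1/100}$. Fix $\Lambda\ge L^2$ and set
$$
N=\tfrac12(\Lambda/L)^s\ge\tfrac12\Lambda^{s/2}\ge\tfrac12T^{s/100},\qquad\delta_1=\delta+\mu T\le\delta+c_0 .
$$
We write $f\lessapprox g$ if $f\le C_\theta e^{\theta N}g$ for every $\theta>0$. All powers of $T$ and $\Lambda$ are $\lessapprox1$.

Let $U=\Phi_t(T,\cdot)$ and $\Theta=\Phi(T,\cdot)-TU$. Define
$$
z=(x-tU(y),\,U(y)),\qquad\tilde z=(a+\Theta(c),\,U(c)),\qquad\kappa:(a,c)\mapsto z .
$$
Lemma 3 gives $\Phi=\Theta+tU+O_\sigma(\delta/T)$ and $tU'\psi=\phi+O_\sigma(\delta/T)$ on $I$. By Taylor's formula,
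$$
z=\tilde z+O_\sigma(\delta/T).\tag{4.1}
$$
In the coordinates $(t,z)$ we have
$$
\partial_x=\partial_{z_1},\quad\partial_y=U'(\partial_{z_2}-t\partial_{z_1}),\quad D=\partial_t+e\cdot\nabla_z,\quad\mathcal B=\alpha\partial_{z_1}+e'\cdot\nabla_z,
$$
where $e=\partial_t\kappa$ and $e'=A\partial_a\kappa-(\alpha,0)$.

Let $H=\nabla^2p=-\nabla F$. We call the following functions of $(t,z)$ the *coefficients*:
$$
Te,\qquad Te',\qquad(U')^{\pm1}-1,\qquad TH,\qquad T^2H_{11},\qquad T^2H_{12}.
$$
By Lemma 3, (4.1) and (G1), they are $O_\sigma(\delta_1)$.

Choose a smooth $\chi$ with $\chi=0$ on $[0,24]$, $\chi=1$ on $[100,\infty)$ and $0\le\chi'\le1/16$. Let $M_0$ be the multiplier in $z$ with symbol $e^{\ell_0}$, where $\ell_0=N\chi(|\xi|/\Lambda)$. With $d=N/\Lambda$,
$$|\ell_0(\xi+\zeta)-\ell_0(\xi)|\le o_0(\zeta):=\min(N,d|\zeta|/16).$$

**Lemma 4.**

(i) If $\hat g$ is supported in $|\xi|\le\Lambda'$, where $\Lambda\le\Lambda'\le100\Lambda$, then $\|P_{>8\Lambda'}(g\circ\kappa^{\pm1})\|\lessapprox e^{-N}\|g\|$.

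(ii) For some fixed $r>0$, every coefficient $q$ satisfies $\|e^{o_0(\zeta)+r\langle\zeta\rangle^\sigma}\partial_t^j\hat q\|\lesssim_j\delta_1$.

*Proof.* For $g$ holomorphic on the tube $|\mathrm{Im}(a,c)|\le d$, take its suprema on the pieces $|\mathrm{Re}\,c-j|\le1$, $j\in\mathbb Z$, and let $\|g\|_{[d]}$ be their $\ell^2$ norm. Plancherel's theorem and Sobolev embedding give
$$
\|e^{3d|\xi|/4}\hat g\|\lesssim\|g\|_{[d]}\lesssim\|\langle\xi\rangle^4e^{d|\xi|}\hat g\| .
$$

Let $\sharp$ indicate that $Y$, $U-\mathrm{id}$ and $A-\alpha$ are replaced by their projections onto $|\xi|\le\Lambda$. For these frequencies $d|\xi|\le\frac12(|\xi|/L)^s$. Use Lemma 3 for $|\xi|\le L^2$ and (3.3) for $|\xi|\ge L^2$. It follows that $\phi^\sharp$, $T\psi^\sharp$, $U^\sharp-\mathrm{id}$, $\Phi^\sharp-tU^\sharp$ and their derivatives are $O(\delta)$ in $\|\cdot\|_{[d]}$.

Consequently the map
$$\kappa^\sharp=(X_1^\sharp-tU^\sharp(X_2^\sharp),\,U^\sharp(X_2^\sharp))$$
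is holomorphic and $O(\delta)$-close to the identity in $C^1$ on the tube of width $d/2$. It is real on real points, so it changes the size of imaginary parts by a factor $1+O(\delta)$. Its inverse is holomorphic on the tube of width $d/3$. By (3.3), all derivatives of $\kappa^{\pm1}-(\kappa^\sharp)^{\pm1}$ are $\lessapprox\delta e^{-2N}$ in $L^2$ on the real domain.

For (i), this gives the bound $(e^{-2N}+e^{d\Lambda'-2d\Lambda'})\|g\|$ in the sense of $\lessapprox$, and $d\Lambda'\ge N$.

For (ii), the same construction gives $\|q-q^\sharp\|\lessapprox\delta_1e^{-2N}$ and $\|e^{d|\zeta|/4}\widehat{q^\sharp}\|\lesssim\delta_1\Lambda^C$. Hence $\|e^{3o_0/2}\hat q\|\lesssim\delta_1\Lambda^C$.

On $|\zeta|\le1/d$ we have $o_0\le1$, and $q=O_\sigma(\delta_1)$ suffices. On $|\zeta|\ge1/d\ge\Lambda^{1/2}$, combine the two bounds by Hölder's inequality, with exponents $2/3$ and $1/3$. Half of the Gevrey decay then absorbs $\Lambda^C$. Time derivatives are treated identically. ∎

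## 5. The linear estimate

Let $\mathbb P$ be the Leray projection and $\mathbb Q=1-\mathbb P$.

**Proposition 5.** Let $T_0$ be large and $\delta_1$ small. If $W$ is a smooth divergence-free field with derivatives in $L^2$, and $\mathbb P(\Box+H)W=G$ on $I$, then
$$
\sup_{t\in I,\ t\ge T}\|M_0W(t)\|\lessapprox e^{N/50}\Big(\sum_{|\gamma|\le1}\|M_0\partial_{t,z}^\gamma W(T)\|+\sup_I\|M_0G\|\Big).
$$

### 5.1. Weights and operator classes

Fix an integer $n>100/s$. For a parameter $\nu\ge T^{1/n}$, put
$$
K=\frac{\langle\xi\rangle}T,\qquad\Gamma(t,\xi)=\frac\nu T+\sum_{1\le l\le T^{1/n}}\Big(l^{2n}+\big(t-\langle\xi\rangle/l\big)^2\Big)^{-1/2}.
$$
Constants in §§5.1–5.3 do not depend on $\nu$ or $T$. The $l$-th summand is comparable to $l/a_l$, where
$$
a_l=l^{n+1}+|lt-\langle\xi\rangle|,\qquad a_l\gtrsim1+K,\qquad K\lesssim l+a_l/T.\tag{5.1}
$$
Direct differentiation gives
$$
T^{-1}\le\Gamma\lesssim1+\nu/T,\qquad|\partial_t\Gamma|\le\Gamma^2,\qquad|\partial_t^j\partial_\xi^\beta\Gamma|\lesssim\Gamma(1+K)^{-|\beta|}.
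$$
Also $\Gamma(\xi)\lesssim\langle\xi-\xi'\rangle\Gamma(\xi')$. For $k\ne0$,
$$
\frac{|k|}{|k|+|\eta-kt|}\lesssim\min\big(|k|^n\Gamma,\ K/|k|\big).\tag{5.2}
$$
For the first bound use the summand $l=|k|$, or use $\Gamma\ge1/T$ if $|k|>T^{1/n}$. For the second, distinguish whether $|\eta|\ge|k|t/2$.

A *weight* is a product $\rho=\Gamma^iK^j$. Let $\Sigma(\rho)$ be the pseudodifferential operators in $z$ whose symbols satisfy
$$|\partial_{t,z}^\gamma\partial_\xi^\beta a|\lesssim\rho\,(1+K)^{-|\beta|}.$$
We use the calculus of [Hö, §§18.4–18.6] for the metric $|dz|^2+(1+K)^{-2}|d\xi|^2$, with symbols periodic in $z_1$. Uniformly in $T$, products lie in $\Sigma(\rho\rho')$, commutators of scalar operators lie in $\Sigma(\rho\rho'/(1+K))$, and $\Sigma(1)$ is bounded on $L^2$.

In particular, commuting $\Sigma(\rho)$ with a vector field of size $O_\sigma(\delta_1/T)$ gives $\delta_1\Sigma(\rho)$. So commutation with $D$ or $\mathcal B$ preserves $\Sigma(\rho)$.

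Write $\rho$ for the multiplier in $z$, and $\tilde\rho$ for the multiplier in $\tilde z$ with the same symbol. By (4.1), the linear isotopy between the two coordinate systems is generated by vector fields of size $O_\sigma(\delta/T)$. The commutator bound and Duhamel's formula along this isotopy give
$$
\|\rho f\|\approx\|\tilde\rho f\|,\qquad\|\rho(\Gamma-\tilde\Gamma)f\|\lesssim\delta_1\|\rho\Gamma f\|.\tag{5.3}
$$

Set $\|f\|_{\tau,\rho}=\|\langle\partial_a\rangle^\tau\tilde\rho f\|$. Let $\mathcal O^m(\rho)$ be the operators $E(t)$ satisfying
$$\|Ef\|_{\tau,\rho'}\lesssim\|f\|_{\tau+m,\rho\rho'}\qquad\text{for all }\tau,\rho'.$$

*Convention.* Only finitely many indices, weights and commutators are used, and their number depends only on $n$. A statement proved by a Neumann series or a contraction is asserted for any prescribed finite set of these seminorms, with $\delta_1$ small accordingly.

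Put $u=V_1-U(y)=O_\sigma(\delta)$, and define
$$\Xi_1=B_1^{-1}\mathcal B,\qquad\Xi_0=D-u\,\Xi_1 .$$
In the coordinates $(t,x,y)$,
$$
\Xi_1=\partial_x+\beta_1\partial_y,\qquad\Xi_0=\partial_t+U\partial_x+\beta_0\partial_y,\qquad\beta_i=O_\sigma(\delta/T).
$$
Unlike $D$ and $\mathcal B$, these fields have Eulerian gradients bounded uniformly in $T$.

The operators $1+\mathcal B$ and $1+\Xi_1$ are small perturbations of $1+\alpha\partial_a$ and $1+\partial_a$, so they are isomorphisms lowering $\tau$ by one. Conjugating by their powers and interpolating gives two rules.

- **(R1)** Let $m$ be an integer. If $E$ and its iterated commutators with $\mathcal B$, or those with $\Xi_1$, satisfy the $\mathcal O^m(\rho)$ bound for one integer $\tau$, then $E\in\mathcal O^m(\rho)$. Thus $\Sigma(\rho)\subset\mathcal O^0(\rho)$.
- **(R2)** If $E\in\mathcal O^m(\rho)$ has norm $O(\delta_1)$ for one $\tau$, then it is *small*, meaning that its norms tend to zero with $\delta_1$. Thus $\Gamma-\tilde\Gamma$ is small in $\mathcal O^0(\Gamma)$.

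Let $\Psi^m(\rho)$ consist of the operators that lie in $\mathcal O^m(\rho)$ together with their iterated commutators with $\Xi_0,\Xi_1$. Order-$m$ pseudodifferential operators in $a$ whose symbols are uniformly smooth in $(t,a,c)$ belong to $\Psi^m(1)$. Indeed, this family is stable under those commutators, and the Calderón–Vaillancourt theorem applies with our temperate weights. Finally, set
$$
\mathcal G^m=\Psi^m(1)\cap\Psi^{m+n}(\Gamma)\cap\Psi^{m-1}(K).
$$
These classes are stable under adjoints in $L^2(dx\,dy)$. Multiplication on either side by $\Psi^{m'}(1)$ maps $\mathcal G^m$ into $\mathcal G^{m+m'}$. Also $T^{-1}\in\mathcal G^0$ and $\mathcal G^{-n}\subset\mathcal O^0(\Gamma)$.

### 5.2. The constraint

Let $S=\partial_x(\partial_x+i\partial_y)^{-1}$, with $S=0$ on functions of $y$ alone. Let
$$Rf=\big((1-S)f,\,-iSf\big).$$
Computing symbols gives $R^*R=1$ and $RR^*=\mathbb P$.

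**Lemma 6.** We have $S\in\mathcal G^0$. As maps $\|\cdot\|_{0,\rho}\to\|\cdot\|_{0,\rho}$ and $\|\cdot\|_{1,\rho}\to\|\cdot\|_{0,\rho}$ respectively, $S$ and $[D,S]$ differ by $O(\delta_1)$ from bounded multipliers in $z$.

*Proof.* Let $S^0$ be the multiplier in $z$ with symbol $ik/(ik-\eta+kt)$. Then
$$S=S^0\big(1+(U'-1)(1-S^0)\big)^{-1}.$$
The last factor commutes with $\partial_x$ and equals $1+O(\delta_1)$ on each space $\|\cdot\|_{0,\rho}$. By (5.2),
$$
\|\partial_x^{-n}Sf\|_{0,\rho}\lesssim\|f\|_{0,\Gamma\rho},\qquad\|Sf\|_{0,\rho}+\|\partial_xSf\|_{0,\rho}\lesssim\|f\|_{0,K\rho}.
$$
Since $\mathcal B-\alpha\partial_x\in\Sigma(K)$, the second bound gives $\|Sf\|_{1,\rho}\lesssim\|f\|_{0,K\rho}$.

Next, $\partial_xf=(\Xi_1+(\partial_y\beta_1))f-\partial_y(\beta_1f)$. Hence
$$
\partial_x^{-j}Sf=\partial_x^{-j-1}S\big(\Xi_1+(\partial_y\beta_1)\big)f-(\partial_x^{-j-1}S\partial_y)(\beta_1f).
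$$
The operator $\partial_x^{-j-1}S\partial_y$ is bounded, and $\beta_1=O_\sigma(1/T)$. Using this identity for $j=0,\dots,n-1$ gives $\|Sf\|_{0,\rho}\lesssim\|f\|_{n,\Gamma\rho}$.

For the commutators, put $S'=\partial_y(\partial_x+i\partial_y)^{-1}=-i(1-S)$. Then
$$
[\Xi_j,S]=-(\partial_x\beta_j)S'+S(\partial_x\beta_j+i\partial_y\beta_j)S'+\mathbf 1_{j=0}\,iSU'S .
$$
So each iterated commutator is a sum of products of $S$ and uniformly smooth functions of $(t,z)$. Each product contains a factor $S$ or $1/T$. Rule (R1) gives first $S\in\Psi^0(1)$, and then $S\in\mathcal G^0$.

The last assertion follows from $[D,S]=[\Xi_0,S]+u[\Xi_1,S]+[u,S]\Xi_1$, which equals $i(S^0)^2+O(\delta_1)$. ∎

For $E\in\mathcal G^m$, both $[D,E]$ and $[\mathcal B,E]$ lie in $\delta_1\mathcal G^{m+1}+\mathcal G^m$. Therefore
$$
R^*\Box R=(D+\mathcal V)^2-\mathcal B^2+\mathcal U,\qquad\mathcal V=R^*[D,R]\in\delta_1\mathcal G^1+\mathcal G^0,\qquad\mathcal U\in\delta_1\mathcal G^2+\mathcal G^1.\tag{5.4}
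$$
Here $\mathcal V$ is skew-symmetric because $R^*R=1$. The operator $\mathcal U$ is symmetric because the other three terms in the identity are formally symmetric. We also write
$$
\mathcal C(f,g)=2[D,R]g+\big([D,[D,R]]-[\mathcal B^2,R]\big)f\ \in\ \mathcal G^1g+\mathcal G^2f,
$$
so that $\Box Rf=R\Box f+\mathcal C(f,Df)$.

### 5.3. The wave action

Let $\Pi$ be the average in $a$, and put
$$\mathcal D=\|f\|_{1/2,\Gamma^{1/2}}^2+\|g\|_{-1/2,\Gamma^{1/2}}^2 .$$

**Lemma 7.** There is a quadratic form $\mathcal A_t(f,g)\approx\|f\|_{1/2,1}^2+\|g\|_{-1/2,1}^2$ with the following property. If $\lambda\ge0$ and
$$
(D+\lambda\tilde\Gamma)f=g+f_1,\qquad(D+\lambda\tilde\Gamma)g=\mathcal B^2f-R^*\mathcal C(f,g)+g_1,
$$
then, with $c_1,C>0$ independent of $\lambda$,
$$
\frac{d\mathcal A}{dt}+(c_1\lambda-C)\mathcal D\le C\mathcal D^{1/2}\big(\|f_1\|_{1/2,\Gamma^{-1/2}}+\|g_1\|_{-1/2,\Gamma^{-1/2}}+\|\Pi g\|_{0,\Gamma^{-1/2}}\big).
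$$

*Proof.* **Step 1: a Riccati equation.** Let $\omega=A|\partial_a|+\Pi$. It commutes with $D$, and $\omega^2=-\mathcal B^2+\Pi$. We construct $Z\in\delta_1\mathcal G^1+\mathcal G^0$ such that
$$
\mathcal R(Z):=[D+\mathcal V,\,i\omega+Z]+(i\omega+Z)^2+\omega^2+\mathcal U\ \in\ \mathcal G^{-n}.\tag{5.5}
$$

On a field line parametrized by $x$, we have $\Xi_1=d/dx$. Define $\omega_0=(1-\Xi_1^2)^{1/2}$ by Fourier series in that parameter. Its complex powers are pseudodifferential operators in $a$, with seminorms polynomial in the imaginary part of the exponent. Moreover $\omega-B_1\omega_0\in\Psi^0(1)$. Comparing Fourier matrix elements gives
$$
[\omega_0,E]=-\int_{\mathbb R}\omega_0^{-1/2+i\theta}\,[\Xi_1^2,E]\,\omega_0^{-1/2-i\theta}\,\frac{d\theta}{2\cosh\pi\theta}.
$$
Thus $[\omega_0,\mathcal G^m]\subset\mathcal G^m$, so factors of $\omega_0$ may be moved to the right modulo lower order.

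For $E_0\in\mathcal G^0$ it follows that
$$
\mathcal R(E_0\omega_0)\equiv\big(2i\alpha E_0+\mathcal LE_0+E_0^2+G_0\big)\omega_0^2\pmod{\mathcal G^1}.
$$
Here $G_0\in\delta_1\mathcal G^0$ is fixed. Writing $\mathcal V\equiv\mathcal V_0\omega_0\pmod{\mathcal G^0}$ with $\mathcal V_0\in\delta_1\mathcal G^0$, the linear map is
$$
\mathcal LE=i(B_1-\alpha)E+iE(B_1-\alpha)+[u,E]\,\Xi_1\omega_0^{-1}+[\mathcal V_0,E].
$$

Norm $\mathcal G^0$ by the three defining bounds at $\tau=0$, for finitely many weights and all commutators up to a fixed length. This is a Banach algebra norm up to a constant, and $\mathcal L$ has norm $O(\delta_1)$. The contraction principle gives $E_0=O(\delta_1)$ for which the bracket vanishes. Rule (R1) gives the bounds for other $\tau$.

Suppose now that the residual is $G_j\omega_0^{2-j}$, with $j\ge1$ and $G_j\in\mathcal G^0$. Add $E_j\omega_0^{1-j}$ to $Z$, where
$$2i\alpha E_j+\mathcal LE_j+E_0E_j+E_jE_0=-G_j$$
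is solved by a Neumann series. This lowers the order of the residual by one. Finitely many steps give (5.5).

**Step 2: removing low tangential frequencies.** Let $\Pi'$ project onto the modes $|k|\ge k_0$ in $a$. Replace $Z$ and $\mathcal V$ by $\Pi'Z\Pi'$ and $\Pi'\mathcal V\Pi'$. Since $1-\Pi'$ has arbitrarily negative order, (5.5) remains true, and (5.4) acquires only an error in $\mathcal O^0(\Gamma)D+\mathcal O^0(\Gamma)$.

The new $Z$ and $\mathcal V$ have size $O(\delta_1+k_0^{-1})$ in $\mathcal O^1(1)$. Fix $k_0$ large.

**Step 3: the invariant.** Let $\mathrm{Re}\,Z=(Z+Z^*)/2$ and $\mathrm{Im}\,Z=(Z-Z^*)/2i$. Put
$$\mathcal P=\mathrm{Re}\,Z,\qquad\Omega=\omega+\mathrm{Im}\,Z,\qquad\tilde g=g+(\mathcal V-\mathcal P)f,$$
and define
$$
\mathcal A=\langle\Omega f,f\rangle+\langle\Omega^{-1}\tilde g,\tilde g\rangle .
$$
A Neumann series gives $\Omega^{-1}\in\mathcal O^{-1}(1)$, and the stated equivalence follows.

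Write $D_1=D+\mathcal V$. First consider the model system $Df=g$, $(D_1^2+\omega^2+\mathcal U)f=0$. The real and imaginary parts of (5.5) give
$$
\begin{gathered}
D_1f=\mathcal Pf+\tilde g,\qquad D_1\tilde g=-\mathcal P\tilde g-(\Omega^2+\mathrm{Re}\,\mathcal R)f,\\
[D_1,\Omega]+\mathcal P\Omega+\Omega\mathcal P=\mathrm{Im}\,\mathcal R .
\end{gathered}
$$
Consequently
$$
\frac{d\mathcal A}{dt}=\langle(\mathrm{Im}\,\mathcal R)f,f\rangle-\langle(\mathrm{Im}\,\mathcal R)\Omega^{-1}\tilde g,\Omega^{-1}\tilde g\rangle-2\,\mathrm{Re}\langle(\mathrm{Re}\,\mathcal R)f,\Omega^{-1}\tilde g\rangle .
$$
This is $O(\mathcal D)$, because $\mathcal R\in\mathcal O^0(\Gamma)$.

The system in the lemma has four further contributions.

- The errors from Step 2 contribute $O(\mathcal D)$.
- The sources $f_1,g_1$ contribute the stated terms, by duality.
- The term $\Pi f$ in $\mathcal B^2f=-\omega^2f+\Pi f$ contributes exactly $2\,\mathrm{Re}\langle\Pi g,f\rangle$, since $Z$ and $\mathcal V$ are annihilated on both sides by $\Pi$.
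- The damping contributes at most $-c_1\lambda\mathcal D$. This is immediate for the constant-coefficient form in $\tilde z$ with $\Omega=\alpha|\partial_a|+\Pi$ and $\tilde g=g$. The difference from that form contributes $O(\delta_1+k_0^{-1})\lambda\mathcal D$. ∎

### 5.4. Proof of Proposition 5

Let $\lambda$ be a large constant, to be fixed before $T_0$ and $\delta_1$. Put $\nu=N/(100\lambda Q)$. Since $1/n<s/100$, we have $\nu\ge T^{1/n}$ when $T_0$ is large. Let $M$ be the multiplier in $z$ with symbol $e^\ell$, where
$$\ell=\ell_0-\lambda\int_0^t\Gamma\,dt' .$$

**Step 1: the weight.** The integral of the $l$-th summand of $\Gamma$ is
$$\operatorname{arsinh}\frac{lt-\langle\xi\rangle}{l^{n+1}}+\operatorname{arsinh}\frac{\langle\xi\rangle}{l^{n+1}} .$$
Use (5.1), together with
$$|\operatorname{arsinh}(x+h)-\operatorname{arsinh}x|\le2\log(1+|h|),\qquad\sum_{l\ge1}\log(1+x/l^m)\lesssim x^{1/m}\quad(m\ge2).$$
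For large $T_0$ we get
$$
\begin{aligned}
&0\le\ell_0-\ell\le N/100+C\lambda T^{1/n}\le N/50,\\
&|\ell(\xi+\zeta)-\ell(\xi)|\le o_0(\zeta)+C\lambda|\zeta|^{1/(n+1)},\\
&|\partial_t^j\partial_\xi^\beta\ell|\lesssim_\lambda\min(1,\Gamma/K)\,(1+K)^{1-|\beta|}\qquad(|\beta|\ge1).
\end{aligned}\tag{5.6}
$$
For the last line, the first derivative is bounded by a multiple of
$$\frac N\Lambda\mathbf 1_{|\xi|\approx\Lambda}+\sum_l\Big(\frac1{a_l}+\frac1{l^{n+1}+\langle\xi\rangle}\Big).$$
This is $O(1)$, and its product with $K$ is $O_\lambda(\Gamma)$ by (5.1). Each further $\xi$-derivative gains a factor $(1+K)^{-1}$.

For a coefficient $q$, the symbol of $MqM^{-1}-q$ is, up to normalization,
$$\int\hat q(\zeta)e^{i\zeta\cdot z}\big(e^{\ell(\xi+\zeta)-\ell(\xi)}-1\big)\,d\zeta .$$
Since $1/(n+1)<\sigma$, the mean value theorem, (5.6) and Lemma 4(ii) give
$$
MqM^{-1}-q\in\delta_1\Sigma(1)\cap\delta_1\Sigma(\Gamma/K).\tag{5.7}
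$$
Constants multiplying $\delta_1$ may now depend on $\lambda$.

**Step 2: the conjugated equation.** Put $M_1=U'M(U')^{-1}$. The operator $\mathbf M=\operatorname{diag}(M_1,M)$ preserves divergence-free fields, and $\mathbf M'=\operatorname{diag}(M,M_1)$ preserves curl-free fields. By (5.7),
$$\mathbf M(\mathbf M')^{-1}=1+E,\qquad E\in\delta_1\Sigma(1)\cap\delta_1\Sigma(\Gamma/K),$$
and $E$ is diagonal.

Let a hat denote conjugation by $\mathbf M$, and put $D_\lambda=D+\lambda\Gamma$. Again by (5.7),
$$
\hat D-D_\lambda,\ \ \hat{\mathcal B}-\mathcal B\in\delta_1\Sigma(\Gamma),\qquad\hat H\in\delta_1T^{-1}\Sigma(1),
$$
and the first row of $\hat H$ lies in $\delta_1T^{-2}\Sigma(1)$.

Define $f$ and $g$ by $Rf=\mathbf MW$ and $g=D_\lambda f$. For a curl-free field $\mathsf p=\mathbb Q\mathsf p$,
$$
\hat\Box Rf+\hat HRf+(1+E)\mathsf p=\mathbf MG.\tag{5.8}
$$
Let $\mathcal N$ denote any expression in
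$$\mathcal O^0(\Gamma)g+\mathcal O^1(\Gamma)f+\mathcal O^0(\Gamma^2)f+\mathcal O^0(1)\mathbf MG$$
whose first three operators are small. The symbol calculus gives
$$
\hat\Box-(D_\lambda^2-\mathcal B^2)\in\delta_1\big(\Sigma(\Gamma)D_\lambda+\Sigma(\Gamma)\mathcal B+\Sigma(\Gamma)+\Sigma(\Gamma^2)\big).
$$
Multipliers in $z$ commute with each other, and $[D,\Gamma]\in\partial_t\Gamma+\delta_1\Sigma(\Gamma)$. So Lemma 6 and (R2) show that:

- $[\Gamma,R]$ and $[[D,\Gamma],R]$ are small in $\mathcal O^0(\Gamma)$;
- $[\Gamma,[D,R]]$ is small in $\mathcal O^1(\Gamma)$;
- $[\Gamma,[\Gamma,R]]$ is small in $\mathcal O^0(\Gamma^2)$.

Thus (5.8) reads
$$
R(D_\lambda g-\mathcal B^2f)+\mathcal C(f,g)+(1+E)\mathsf p=\mathcal N .
$$
Applying $\mathbb Q$ gives
$$
\mathsf p=(1+\mathbb QE)^{-1}\mathbb Q(\mathcal N-\mathcal C),\qquad E\mathsf p=(1+E\mathbb Q)^{-1}E\mathbb Q(\mathcal N-\mathcal C).\tag{5.9}
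$$
Since $E\in\delta_1\mathcal O^0(\Gamma/K)$ and $\mathcal G^m\subset\mathcal O^{m-1}(K)$, the term $E\mathsf p$ has the form $\mathcal N$. Applying $R^*$ therefore gives
$$D_\lambda g=\mathcal B^2f-R^*\mathcal C(f,g)+\mathcal N .$$

Replace $\Gamma$ by $\tilde\Gamma$ in the damping, using (R2), and apply Lemma 7. Also estimate $\|f\|_{-1/2,\Gamma}^2$ directly from $D_\lambda f=g$, using $|\partial_t\Gamma|\le\Gamma^2$. With
$$\mathcal A'=\mathcal A+\|f\|_{-1/2,\Gamma}^2,\qquad\mathcal D'=\mathcal D+\|f\|_{-1/2,\Gamma^{3/2}}^2,$$
we obtain
$$
\frac{d\mathcal A'}{dt}+(c_1\lambda-C)\mathcal D'\le C\|\Pi g\|_{0,\Gamma^{-1/2}}^2+CT\|\mathbf MG\|^2.\tag{5.10}
$$
Here and in Step 3, $C$ is independent of $\lambda$, provided $\delta_1$ is small in terms of $\lambda$.

**Step 3: the mean along field lines.** If $\nu>T$, then $\Gamma\ge1$, and the first term on the right of (5.10) is $O(\mathcal D)$. In that case set $\mathsf m=0$.

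Suppose $\nu\le T$, so that $\Gamma\lesssim1$. On scalars, let a hat denote conjugation by $M_1$. The operator $\hat\Pi$ is the Riesz projection
$$\frac1{2\pi i}\oint_{|\zeta|=\alpha/2}(\zeta-\hat{\mathcal B})^{-1}d\zeta .$$
Expanding the resolvent around that of $\mathcal B$ gives $\hat\Pi-\Pi\in\delta_1\mathcal O^{-2}(\Gamma)$. Since $\hat\Pi$ is idempotent, it also lies in $\mathcal O^{-2n-3}(1)$.

Put $\mathsf m=\hat\Pi(\hat DRf)_1$. Up to a small term in $\mathcal O^0(\Gamma)f$, we have $(\hat DRf)_1=g-Sg-[D,S]f$. Lemma 6 therefore gives
$$
\|\mathsf m-\Pi g\|_{0,\Gamma^{-1/2}}\le C\mathcal D^{1/2}.\tag{5.11}
$$

Because $[\hat D,\hat\Pi]=0$ and $\hat\Pi\hat{\mathcal B}=0$, equation (5.8) gives
$$\hat D\mathsf m=\hat\Pi\big(\mathbf MG-\hat HRf-(1+E)\mathsf p\big)_1 .$$
The pressure term gains two factors of $\Gamma$. One comes from (5.9), which shows that
$$\mathsf p\in\mathcal O^{n+2}(\Gamma)(f,g)+\mathcal O^0(1)\mathbf MG.$$
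The other comes from the identity $\mathsf p_1=S(\mathsf p_1+i\mathsf p_2)$ for curl-free fields, with $S\in\mathcal O^n(\Gamma)$. The operator $\hat\Pi$ absorbs the tangential derivatives. The first row of $\hat H$ also gains two factors, since $T^{-2}\le\Gamma^2$. Hence
$$\|\hat D\mathsf m\|_{0,\Gamma^{-3/2}}\le C\mathcal D^{1/2}+CT^{3/2}\|\mathbf MG\| .$$
Since $\hat D-D-\lambda\tilde\Gamma$ is small in $\mathcal O^0(\Gamma)$ and $|\partial_t\Gamma|\le\Gamma^2$, it follows that
$$
\frac d{dt}\|\mathsf m\|_{0,\Gamma^{-1}}^2+(\lambda-C)\|\mathsf m\|_{0,\Gamma^{-1/2}}^2\le C\mathcal D+CT^3\|\mathbf MG\|^2.\tag{5.12}
$$

**Step 4: conclusion.** Combine (5.10)–(5.12) and fix $\lambda$ large. In both cases,
$$\frac d{dt}\big(\mathcal A'+\|\mathsf m\|_{0,\Gamma^{-1}}^2\big)\lesssim T^3\|\mathbf MG\|^2 .$$
This energy controls $\|\mathbf MW\|^2\approx\|MW\|^2$. Since $f=(\mathbf MW)_1+i(\mathbf MW)_2$, its value at time $T$ is $\lessapprox\sum_{|\gamma|\le1}\|M_0\partial^\gamma W(T)\|^2$. Integrating in time and using the first line of (5.6) proves the proposition. ∎

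## 6. The high frequencies

We now improve (H). Let $Y^\flat=P_{>\Lambda}Y$ and $X^\sharp=X-Y^\flat$, and regard $Y^\flat$ as an Eulerian vector field $W^0$. By (3.3) and $Q^{s/100}=2$,
$$
\|\partial^\gamma W^0\|\lessapprox\delta e^{-2N}\ \text{ on }I,\qquad\|\partial^\gamma W^0(T)\|\lessapprox\delta e^{-4N}.\tag{6.1}
$$

Call $g$ *acceptable* if $\|M_0\partial_{t,z}^\gamma g\|\lessapprox\delta e^{-2N}$ on $I$ for all $\gamma$. Every function considered below has unweighted derivatives $\lessapprox\delta e^{-2N}$. By (3.2), it therefore suffices to check $\gamma=0$. By Lemma 4(ii), acceptability is preserved by $\partial_x$, $\partial_y$, $D$, $\mathcal B$ and $H$.

Expand the equations $\{X_1,X_2\}=1$ and $\sum_i\{\Box X_i,X_i\}=0$. Use the identities
$$\operatorname{curl}\Box W^0=\sum_i\{\Box Y_i^\flat,X_i\},\qquad\operatorname{curl}(HW^0)=\sum_i\{F_i,Y_i^\flat\}.$$
The result is
$$
\begin{aligned}
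\operatorname{div}W^0&=\{Y_1^\flat,Y_2^\flat\}+\big(1-\{X_1^\sharp,X_2^\sharp\}\big),\\
\operatorname{curl}(\Box+H)W^0&=\sum_i\{\Box Y_i^\flat,Y_i^\flat\}-\sum_i\{\Box X_i^\sharp,X_i^\sharp\}.
\end{aligned}\tag{6.2}
$$
The terms quadratic in $Y^\flat$ are $\lessapprox\delta e^{-4N}$. So is the contribution of $P_{>\Lambda}(A^2-\alpha^2)$, since $\Lambda^s=2NL^s$. These terms are acceptable because $M_0\le e^N$.

What remains on each right side has frequency at most $3\Lambda$ in labels. It is $\lessapprox\delta e^{-2N}$, because the left side is. By Lemma 4(i) it is acceptable too. Thus both expressions in (6.2) are acceptable.

For any smooth vector field $G$,
$$
\|M_0G\|\lesssim\|G\|+\|M_0\operatorname{div}G\|+\|M_0\operatorname{curl}G\|.\tag{6.3}
$$
To see this, apply the div–curl identity for $(\partial_{z_1},\partial_{z_2}-t\partial_{z_1})$ to $M_0G$. The error caused by $U'-1$ is absorbed using Lemma 4(ii). The symbol of this gradient has modulus at least one except when $k=0$ and $|\eta|<1$, where $M_0=1$.

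By (6.3), $\mathbb QW^0$ is acceptable. Put $W=\mathbb PW^0$ and $G=\mathbb P(\Box+H)W$. Then $\operatorname{div}G=0$, and
$$\operatorname{curl}G=\operatorname{curl}(\Box+H)(W^0-\mathbb QW^0)$$
is acceptable. So $G$ is acceptable. Proposition 5 and (6.1) now give
$$\|M_0W^0(t)\|\lessapprox\delta e^{-2N+N/50}\qquad(t\in I,\ t\ge T).$$

Split $W^0$ at $z$-frequency $100\Lambda$. Apply Lemma 4(i) to the lower part, and use $M_0=e^N$ on the upper part. This yields
$$\|P_{>800\Lambda}Y(t)\|\lessapprox e^{-N}\|M_0W^0(t)\|,\qquad\text{hence}\qquad\|P_{>800\Lambda}Y(t)\|\le C\delta e^{-2.9N}.$$
Since $800^{1/20}<1.4$, we have $(800\Lambda/L)^s\le2.8N$. For large $T_0$, this proves (H) with $\delta/2$ at all frequencies $\Lambda'\ge800L^2$.

For $L^2\le\Lambda'\le800L^2$, (L) gives $\|P_{>\Lambda'}Y\|\lesssim\delta t\,e^{-(\Lambda')^\sigma}$. This suffices, because $(\Lambda'/L)^s\lesssim(\Lambda')^{s/2}$ and $\sigma>s/2$. Proposition 2 is proved. ∎

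## 7. Proof of Theorem 1

Fix $T_0$ and $c_0$ as above, and take $\varepsilon$ so small that $\delta=C(T_0)\varepsilon$ is admissible.

**Existence.** By (G1), (G2) and $s<s_0$, the best constants in (L) and (H) are continuous in time, apart from downward jumps at the times $T_j$. The bound (L) keeps the $H^4$ norm finite. Proposition 2 and continuation therefore give existence, together with Lemma 3, for $\mu t\le c_0$.

**Stability.** By Lemma 3, and by (3.1) for bounded times,
$$(X_1-\Phi(t,X_2),X_2)=(a,c)+O_\sigma(\varepsilon/\langle t\rangle).$$
Also $V\pm B=(\partial_t\pm A\partial_a)X$. Hence, by (G1),
$$
\begin{aligned}
(v_1\pm b_1)(t,x+\Phi,y)&=\Phi_t-y\pm(A-\alpha)+w_\pm(t,x,y)+O_\sigma(\varepsilon/\langle t\rangle),\\
(v_2\pm b_2)(t,x+\Phi,y)&=O_\sigma(\varepsilon/\langle t\rangle).
\end{aligned}\tag{7.1}
$$
This proves (a).

**Growth.** On nonzero modes, the propagator linearized at the equilibrium is bounded above and below in $L^2$. We recall the argument of [K].

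Let $q_1,q_2$ be the Fourier transforms of vorticity and current in Couette coordinates, divided by $(k^2+(\eta-kt)^2)^{1/2}$. With $\vartheta=k(\eta-kt)/(k^2+(\eta-kt)^2)$,
$$q_1'=\vartheta q_1+i\alpha kq_2,\qquad q_2'=-\vartheta q_2+i\alpha kq_1 .$$
For $\tilde q_1=q_1-\vartheta q_2/(i\alpha k)$ this becomes
$$\tilde q_1'=i\alpha kq_2+\frac{\vartheta^2-\vartheta'}{i\alpha k}q_2,\qquad q_2'=i\alpha k\tilde q_1 .$$
The claim follows from Gronwall's inequality, since $\int(\vartheta^2+|\vartheta'|)\,dt\lesssim1$.

By (a), the quadratic terms $(v\mp b)\cdot\nabla(v\pm b)$ are $O(\varepsilon^2)$ in $L^2$. Duhamel's formula gives the first inequality in (b) for $t\le t_1=\varepsilon^{-1/2}$.

For $t\ge t_1$, (2.3) and Lemma 3 give $\|w_\pm(t)\|=\|w_\pm(t_1)\|+O(\varepsilon^2)$. By (7.1),
$$\|(v\pm b)_{\ne}\|=\|w_\pm\|+O(\varepsilon/\langle t\rangle).$$
So the first inequality persists. Differentiating (7.1) gives
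$$\operatorname{curl}(v\pm b)(t,x+\Phi,y)=\Phi_y\,\partial_xw_\pm+O_\sigma(\varepsilon).$$
Since $\Phi_y=t+O(\varepsilon\langle t\rangle)$ and $\|\partial_xw_\pm\|\ge\|w_\pm\|$, the rest of (b) follows after adjusting constants.

**Scattering.** If $\mu=0$, then $A=\alpha$. Integrating (2.3) with $F_1=O_\sigma(\varepsilon\langle t\rangle^{-3})$ gives
$$
\begin{gathered}
\Phi_t=U_\infty+O_\sigma(\varepsilon\langle t\rangle^{-2}),\qquad\Phi=tU_\infty+\Theta_\infty+O_\sigma(\varepsilon\langle t\rangle^{-1}),\\
w_\pm=w_\pm^\infty(a\pm\alpha t,c)+O_\sigma(\varepsilon\langle t\rangle^{-2}).
\end{gathered}
$$
Insert these into (7.1), use (G1), and set $f_\pm(x,y)=w_\pm^\infty(x-\Theta_\infty(y),y)$. This proves (c). ∎
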